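\documentclass[a4paper,12pt]{amsart}
\usepackage{times,a4wide,amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ss}{\mathcal S}
\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cor}{Cor}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ide}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{nonumbering}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{convention}{Conventions}

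\begin{document}

\title[Nilpotence and Bloch's conjecture for correspondences]{Nilpotence and Bloch's conjecture for correspondences on some very general surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bloch's conjecture, up to nilpotence, for all self-correspondences of a very general surface in a linear system of dimension at least $2$ on a rationally connected threefold. This applies to the universal covers of numerical Campedelli surfaces with fundamental group of order $9$, and to surfaces of any degree in $\PP^3$. We also prove the nilpotence conjecture for very general complete intersections of any dimension.
\end{abstract}

\maketitle

For a smooth projective complex surface $S$, let $A^2(S)$ be the Chow group of $0$-cycles, and let $T(S)\subset A^2(S)$ be the Albanese kernel. Bloch predicted that the action of a correspondence on $T(S)$ is governed by its action on $2$-forms:

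\begin{conjecture}[Bloch \cite{B}]\label{conj}
If $\Gamma\in A^2(S\times S)_\QQ$ acts as zero on $H^{2,0}(S)$, then it acts as zero on $T(S)$.
\end{conjecture}

For the diagonal, this says that $p_g(S)=0$ implies $T(S)=0$. Laterveer \cite{Lat} proved this for numerical Campedelli surfaces with algebraic fundamental group $G$ of order $9$. A general such surface is a quotient $V/G$, where $V$ is a surface with $p_g=8$ in a rational threefold. The core of \cite{Lat} is a proof of conjecture \ref{conj} for one correspondence on a very general $V$, namely the average $\Delta_G$ of the graphs of the elements of $G$. A recent preprint of OpenAI \cite{OAI} proves that $T(S)=0$ for all surfaces with $p_g=0$; a proof has also been announced by Guletski\u{\i} \cite{Gu}.

Much less is known when $p_g>0$. There are two general results, and both conclude that $\Gamma$ acts \emph{nilpotently} on $T(S)$. Kimura's theorem \cite{Kim} applies to every $\Gamma$, but it requires $S$ to have finite-dimensional motive. As far as we know, this is open for the surfaces $V$ above, and for general surfaces of degree at least $5$ in $\PP^3$. Voisin's theorem \cite[Theorem 0.3]{V2} applies to families $\Ss\to B$ of regular surfaces with $\Ss\times_B\Ss$ rationally connected, but it requires $\Gamma$ to come from a cycle on $\Ss\times_B\Ss$.

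In this note we remove the last requirement for the very general fibre. Here is a concrete form of the result.

\begin{nonumbering}[= theorem \ref{main} and proposition \ref{examples}(i)]
Let $W$ be a smooth projective threefold which is rationally connected or has finite-dimensional motive. Let $\Lambda$ be a linear system on $W$ of dimension at least $2$ whose general member is smooth and connected. Let $S$ be a very general member of $\Lambda$, and let $\Gamma\in A^2(S\times S)_\QQ$ be any correspondence.

\noindent
(i) If $\Gamma$ is homologically trivial, then $\Gamma$ is nilpotent.

\noindent
(ii) If $\Gamma$ acts as zero on $H^{2,0}(S)$, then $\Gamma$ acts nilpotently on $T(S)$.
\end{nonumbering}

Taking $S=V$ and $\Gamma=\Delta_G$ gives back the theorem of \cite{Lat} (corollary \ref{camp}). The genericity needed is mild. For a surface in $\PP^3$, it is enough that two coefficients of the equation be algebraically independent over the others (corollary \ref{p3}). The method also works in higher dimension:

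\begin{nonumbering}[= corollary \ref{ci}]
Let $X\subset\PP^N$ be a very general complete intersection, of any dimension $n$ and any multidegree. Then every homologically trivial $\Gamma\in A^n(X\times X)_\QQ$ is nilpotent.
\end{nonumbering}

The difficulty is the following. A correspondence on a very general fibre spreads out only after a base change, and base change destroys rational connectedness. One can take the trace down to the original base, but the trace may well be zero. We therefore consider the whole ring of homologically trivial correspondences, with its Galois action. By a theorem of Bergman and Isaacs \cite{BI}, this ring is nilpotent as soon as its subring of invariants is (proposition \ref{ascent}). The invariants can be treated by Voisin's method of spread \cite{V1}, \cite{V2}, \cite{V3}, provided the index of nilpotence is bounded uniformly (proposition \ref{generic}). The proofs do not use \cite{OAI} or \cite{Gu}.

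We do not prove conjecture \ref{conj} in full. Like Kimura and Voisin we obtain nilpotence, which gives vanishing for projectors but not in general. Moreover, on special fibres we only reach correspondences that deform after some base change.

\begin{convention}
All fields have characteristic $0$. Varieties are irreducible, and they are defined over $\C$ unless another field is named. We write $A^i(X)$ for the Chow group in codimension $i$, and $A^i_{hom}(X)$ for the subgroup of homologically trivial classes. Singular cohomology has rational coefficients. By Rojtman's theorem \cite{Roj}, $T(S)$ is a $\QQ$-vector space.

For $X$ smooth projective of dimension $n$ over a field $K$, we write $\cor(X)$ for the ring $A^n(X\times_K X)_\QQ$. Products and powers in this ring refer to composition. We write $\NN(X)\subset\cor(X)$ for the ideal of correspondences whose class in the $\ell$-adic cohomology of $(X\times X)_{\bar K}$ is zero.

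Suppose a family over a variety $B$ is defined over a subfield $k\subset\C$. A point $b\in B(\C)$ is \emph{$k$-generic} if it maps to the generic point of the $k$-model of $B$. One can always take $k$ countable, and then the very general point of $B$ is $k$-generic.
\end{convention}

\section{Preliminaries}

\subsection{Nilpotent rings}

Let $R$ be an associative $\QQ$-algebra, not necessarily unital. We say that $R$ is \emph{nilpotent} if there is an $m$ such that all products of $m$ elements vanish. We say that $R$ is \emph{nil of bounded index} if there is an $m$ such that $x^m=0$ for all $x\in R$.

\begin{theorem}[Nagata--Higman \cite{Hi}]\label{nh}
If $R$ is nil of bounded index, then $R$ is nilpotent.
\end{theorem}

\begin{theorem}[Bergman--Isaacs \cite{BI}]\label{bi}
Let a finite group $H$ act on $R$ by ring automorphisms. If the subring of invariants $R^H$ is nilpotent, then $R$ is nilpotent.
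\end{theorem}

\subsection{Two nilpotence results for cycles}

\begin{theorem}[Kimura \cite{Kim}, Andr\'e--Kahn \cite{AK}]\label{kimura}
Let $W$ be a smooth projective variety with finite-dimensional motive, and let $K\supset\C$ be a field. Then $\NN(W_K)$ is nilpotent.
\end{theorem}

\begin{proof}
The motive of $W_K$ is again finite-dimensional, so \cite[Proposition 9.1.14]{AK} applies.
\end{proof}

The next statement is the nilpotence theorem of Voevodsky \cite{Voe} and Voisin \cite{V0}. We need the bound on the index.

\begin{proposition}\label{vv}
Let $C$ be a smooth projective curve of genus $g$, and let $z\in A^1_{hom}(C)_\QQ$. Let $X$ be smooth projective of dimension $n$ over a field $K\supset\C$, and let $\Theta\in A^n(C_K\times X\times X)_\QQ$. Then $\alpha:=\Theta_*(z_K)\in\cor(X)$ satisfies $\alpha^{2g+1}=0$.
\end{proposition}

\begin{proof}
Put $m=2g+1$. The external power $z^{\times m}$ is symmetric and lies in the Chow group of $h^1(C)^{\otimes m}$. It is zero because $\mathrm{Sym}^m h^1(C)=0$ \cite[Theorem 4.2]{Kim}. Hence $\alpha^{\times m}=(\Theta^{\times m})_*(z_K^{\times m})=0$. The composition $\alpha^m$ is obtained from $\alpha^{\times m}$ by a pullback and a pushforward.
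\end{proof}

\subsection{Degenerate correspondences}

Let $S$ be a smooth projective surface. We call $\Gamma\in\cor(S)$ \emph{degenerate} if it vanishes on $S^\circ\times S^\circ$ for some dense open $S^\circ\subset S$. Let $H^2_{tr}(S)\subset H^2(S)$ be the smallest sub-Hodge structure containing $H^{2,0}(S)$.

\begin{proposition}[Kahn--Murre--Pedrini \cite{KMP}]\label{kmp}
The degenerate correspondences form a two-sided ideal of $\cor(S)$, which acts as zero on $T(S)$. There is an idempotent $\pi\in\cor(S)$ such that $\Delta_S-\pi$ is degenerate and the class of $\pi$ is the orthogonal projector onto $H^2_{tr}(S)$.
\end{proposition}

\subsection{Extending the ground field}

Let $X$ be smooth projective over $K$, and let $F/K$ be a field extension. Base change is an injective ring homomorphism $\cor(X)\to\cor(X_F)$ \cite[Appendix to Lecture 1]{B}, and $\NN(X)$ is the preimage of $\NN(X_F)$. The following observation is the main new ingredient of this note.

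\begin{proposition}\label{ascent}
Assume that $\NN(X)$ is nil of bounded index. Then $\NN(X_F)$ is nilpotent for every finitely generated extension $F/K$. For an arbitrary extension $F/K$, every element of $\NN(X_F)$ is nilpotent.
\end{proposition}

\begin{proof}
Every cycle is defined over a finitely generated extension of $K$, so it suffices to prove the first assertion. Write $F$ as a finite extension of a purely transcendental extension $F_0=K(t_1,\dots,t_r)$. Let $F_1$ be a Galois closure of $F/F_0$, with group $H$.

By theorem \ref{nh}, $\NN(X)$ is nilpotent. By homotopy invariance and localization, the maps
\[ A^n(X\times X)\ \to\ A^n(X\times X\times\mathbb A^r)\ \to\ A^n\bigl((X\times X)_{F_0}\bigr) \]
are surjective. Hence $\NN(X_{F_0})=\NN(X)$ is nilpotent.

The group $H$ acts on $\cor(X_{F_1})$ by base change along automorphisms of $F_1$. So it acts by ring automorphisms, and it preserves $\NN(X_{F_1})$. With rational coefficients, an invariant class is the pullback of $1/|H|$ times its pushforward to $F_0$. It follows that
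\[ \NN(X_{F_1})^H=\NN(X_{F_0})\ . \]
By theorem \ref{bi}, $\NN(X_{F_1})$ is nilpotent, and hence so is its subring $\NN(X_F)$.
\end{proof}

\begin{corollary}\label{vg}
Let $\XX\to B$ be a smooth projective family, defined over $k\subset\C$. Let $X_\eta$ be its generic fibre, over the field $\C(B)$. Assume that $\NN(X_\eta)$ is nil of bounded index. Then for every $k$-generic $b\in B(\C)$, all elements of $\NN(X_b)$ are nilpotent.
\end{corollary}

\begin{proof}
Let $X$ be the generic fibre of the $k$-model, over the field $k(B)$. Then $\NN(X)$ is a subring of $\NN(X_\eta)$, so it is nil of bounded index. The point $b$ gives an embedding $k(B)\subset\C$, and $X_b$ is the base change of $X$ along this embedding. Now apply proposition \ref{ascent}.
\end{proof}

\section{The families of surfaces}

\begin{definition}\label{adm}
Let $B$ be a smooth quasi-projective variety, and let $\Ss\to B$ be a smooth projective morphism whose fibres are connected surfaces. The family is \emph{admissible} if there are a smooth projective variety $W$ with finite-dimensional motive and a morphism $f\colon\Ss\to W$ such that
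\[ \psi:=f\times f\colon\ \Ss\times_B\Ss\ \to\ W\times W \]
is dominant, with general fibre birational to a smooth projective rationally connected variety.
\end{definition}

When $W$ is a point, this is the geometric hypothesis of \cite[Theorem 0.3]{V2}. We do not require the fibres to be regular.

\begin{proposition}\label{examples}
The following families are admissible. In (i) and (ii), $W$ is a smooth projective variety which is rationally connected or has finite-dimensional motive, and base points are allowed.

\noindent
(i) The smooth members of a linear system $\Lambda$ on a threefold $W$, provided $\dim\Lambda\ge2$ and the general member is smooth and connected.

\noindent
(ii) The smooth surfaces $S=D_1\cap\dots\cap D_c$, where $\dim W=c+2$ and $D_i$ runs through a linear system $\Lambda_i$. Here we assume that the general $S$ is a smooth connected surface, and that two general points of $S$ impose independent conditions on each $\Lambda_i$.

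\noindent
(iii) The smooth cyclic covers $\{z^m=s\}$ of a smooth projective surface $W$ with finite-dimensional motive. Here $s\in H^0(W,L^{\otimes m})$, and $L^{\otimes m}$ is ample and base point free.
\end{proposition}

\begin{proof}
(ii) Let $O\subset W\times W$ be the open set of pairs imposing two independent conditions on each $\Lambda_i$. The variety
\[ \bigl\{(D_1,\dots,D_c,x,y)\ \big\vert\ (x,y)\in O\ \text{and}\ x,y\in D_i\ \text{for all }i\bigr\} \]
is a fibre product of projective bundles over $O$. By assumption, it shares a non-empty open subset with the irreducible variety $\Ss\times_B\Ss$. So $\Ss\times_B\Ss$ is birational over $W\times W$ to $W\times W\times\PP^e$, for some $e\ge0$. If $W$ has finite-dimensional motive, let $f$ be the projection to $W$. If $W$ is rationally connected, let $f$ be the map to a point.

(i) The system $\Lambda$ cuts out a linear system of dimension at least $1$ on a general member $S$. Hence two general points of $S$ impose independent conditions on $\Lambda$, and (ii) applies.

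(iii) Let $f$ be the covering map. The fibre of $\psi$ over a general pair $(x,y)$ is a non-empty open subset of
\[ \bigl\{(s,z_1,z_2)\ \big\vert\ z_1^m=s(x),\ z_2^m=s(y)\bigr\}\ . \]
This is an affine bundle over the plane $L_x\times L_y$, so it is rational.
\end{proof}

\begin{remark}
According to \cite[Corollary 1.3]{OAI}, every surface with $p_g=0$ can be taken as $W$ in (iii).
\end{remark}

\begin{notation}\label{not}
By Mendes Lopes--Pardini \cite{MLP} (see also \cite[Section 2]{Lat}), numerical Campedelli surfaces with algebraic fundamental group $G$ of order $9$ form two irreducible families. The general member of either family is a free quotient $V/G$, where $V$ is a smooth member of a base point free linear system $\Lambda\subset|3H|$ of $G$-invariant divisors on a threefold $W$. The data are as follows:

\noindent
(Type A) $W=\PP^1\times\PP^1\times\PP^1$, $H=\OO(1,1,1)$ and $G=\ZZ_9$;

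\noindent
(Type B1) $W\subset\PP^2\times(\PP^2)^*$ is the flag variety, $H=\OO(1,1)$ and $G=\ZZ_3^2$.

\noindent
In both cases $W$ is rational and $\Lambda$ is ample and base point free. Hence the surfaces $V$ form an admissible family, by proposition \ref{examples}(i).
\end{notation}

\section{An intermediate result}

\begin{proposition}\label{generic}
Let $\Ss\to B$ be an admissible family, with generic fibre $S_\eta$ over $K:=\C(B)$. Then $\NN(S_\eta)$ is nil of bounded index.
\end{proposition}

The proof is modelled on that of \cite[Theorem 0.3]{V2}, but all auxiliary data must now be chosen independently of the correspondence. Put $M:=W\times W$. Fix a smooth projective compactification $Y$ of $\Ss\times_B\Ss$ on which $\psi$ extends to a morphism $\psi\colon Y\to M$. The general fibre of this morphism is smooth and rationally connected.

\begin{lemma}\label{curve}
There are a smooth projective curve $C$ and a cycle $\Theta\in A^2(C\times Y)_\QQ$ such that
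\[ A^2_{hom}(Y)_\QQ=\psi^*A^2_{hom}(M)_\QQ+\Theta_*A^1_{hom}(C)_\QQ\ . \]
\end{lemma}

\begin{proof}
We use the Bloch--Srinivas argument \cite{BS}, relative to $M$. Let $d=\dim Y$. Let $\xi\in A^{d-\dim M}(Y)_\QQ$ be a multiple of a power of an ample class, normalized so that $\psi_*\xi=[M]$. The correspondence
\[ P:=p_1^*\xi\cdot(\psi\times\psi)^*\Delta_M\ \in A^d(Y\times Y)_\QQ \]
acts by $P_*\gamma=\psi^*\psi_*(\xi\cdot\gamma)$.

Restrict $\Delta_Y$ and $P$ to the generic point of the second factor. Both become $0$-cycles of degree $1$ on the fibre $Y\times_M\spec\C(Y)$. This fibre is rationally connected, so the two $0$-cycles agree in its Chow group with rational coefficients. Hence $\Delta_Y-P$ is supported on $Y\times D$ for some divisor $D\subset Y$. Let $j\colon\wt D\to Y$ be a resolution of $D$, possibly disconnected. We can write
\[ \Delta_Y=P+(\ide\times j)_*Z\ ,\qquad Z\in A^{d-1}(Y\times\wt D)_\QQ\ . \]
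For $\gamma\in A^2_{hom}(Y)_\QQ$ this gives
\[ \gamma=\psi^*\psi_*(\xi\cdot\gamma)+j_*Z_*\gamma\ . \]
Here $\psi_*(\xi\cdot\gamma)\in A^2_{hom}(M)_\QQ$ and $Z_*\gamma\in A^1_{hom}(\wt D)_\QQ=\pic^0(\wt D)_\QQ$.

Finally, choose a curve $C\to\pic^0(\wt D)$ whose Jacobian maps onto $\pic^0(\wt D)$. Pull the class of the Poincar\'e bundle back to $C\times\wt D$, and let $\Theta$ be its pushforward to $C\times Y$.
\end{proof}

\begin{lemma}\label{fifth}
For every $\Gamma\in\NN(S_\eta)$, the correspondence $\Gamma^5$ is the restriction of an element of $A^2_{hom}(Y)_\QQ$.
\end{lemma}

\begin{proof}
Put $Y^\circ:=\Ss\times_B\Ss$, and extend $\Gamma$ to a relative correspondence $\Gamma_B\in A^2(Y^\circ)_\QQ$. Its fibrewise cohomology class is locally constant and vanishes at the geometric generic point, so it vanishes everywhere. In other words
\[ [\Gamma_B]\in L^1H^4(Y^\circ)\ , \]
where $L^\bullet$ is the Leray filtration for the projection to $B$.

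Relative correspondences are composed by the formula $p_{13*}(p_{12}^*(-)\cdot p_{23}^*(-))$ on $\Ss\times_B\Ss\times_B\Ss$. The Leray filtration is multiplicative. It is also preserved by $p_{12}^*$, $p_{23}^*$ and $p_{13*}$, because these are induced by morphisms of complexes of sheaves on $B$. Therefore
\[ [\Gamma_B^5]\in L^5H^4(Y^\circ)=0\ . \]
(Compare \cite{Di} for a related statement over a field.)

Let $\gamma\in A^2(Y)_\QQ$ be any extension of $\Gamma_B^5$. Let $\wt E$ be the disjoint union of resolutions of the components of $Y\setminus Y^\circ$. The class $[\gamma]$ vanishes on $Y^\circ$, so it lies in the image of the Gysin map from $\wt E$ \cite[Corollaire 8.2.8]{De}. By semisimplicity of polarizable Hodge structures, it is the image of a Hodge class. This class has degree $2$ or $0$ on each component of $\wt E$, so it is algebraic by the Lefschetz $(1,1)$ theorem. Subtracting the corresponding cycle makes $\gamma$ homologically trivial and does not change its restriction to $Y^\circ$.
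\end{proof}

\begin{proof}[Proof of proposition \ref{generic}]
Let $f_*$ denote the graph of $f\colon S_\eta\to W_K$, and let $f^*$ denote its transpose. For $\delta\in A^2_{hom}(M)_\QQ$, the restriction of $\psi^*\delta$ to $S_\eta\times_K S_\eta$ is the composition $f^*\delta f_*$. Let $I\subset\cor(S_\eta)$ be the two-sided ideal generated by these correspondences.

By theorem \ref{kimura}, there is an integer $\nu$ with $\NN(W_K)^\nu=0$. A product of $\nu+1$ elements of $I$ is a sum of terms
\[ a_0f^*\,(\delta_1f_*a_1f^*)\cdots(\delta_\nu f_*a_\nu f^*)\,\delta_{\nu+1}f_*a_{\nu+1}\ ,\qquad a_i\in\cor(S_\eta)\ . \]
Each bracket is an element of $\NN(W_K)$. Hence $I^{\nu+1}=0$.

Let $g$ be the genus of the curve $C$ of lemma \ref{curve}, and let $\Gamma\in\NN(S_\eta)$. Lemmas \ref{curve} and \ref{fifth} give
\[ \Gamma^5=\beta+\alpha\ ,\qquad \beta\in I\ ,\quad \alpha=(\Theta_\eta)_*(z_K)\ , \]
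where $z\in A^1_{hom}(C)_\QQ$ and $\Theta_\eta$ is the restriction of $\Theta$ to the generic fibre. By proposition \ref{vv} we have $\alpha^{2g+1}=0$. So $\Gamma^{5(2g+1)}\in I$, and
\[ \Gamma^{5(2g+1)(\nu+1)}=0\ . \]
The integers $g$ and $\nu$ do not depend on $\Gamma$.
\end{proof}

\section{The main result}

\begin{theorem}\label{main}
Let $\Ss\to B$ be an admissible family, defined over $k\subset\C$. Let $S$ be the fibre over a $k$-generic point (for instance, a very general fibre).

\noindent
(i) Every homologically trivial $\Gamma\in A^2(S\times S)_\QQ$ is nilpotent.

\noindent
(ii) If $\Gamma\in A^2(S\times S)_\QQ$ acts as zero on $H^{2,0}(S)$, then some power of $\Gamma$ is degenerate. In particular, $\Gamma$ acts nilpotently on $T(S)$.

\noindent
(iii) Let $\Ss'\to B'$ be the base change along any dominant morphism $B'\to B$, with $B'$ smooth and quasi-projective. Suppose that $\Gamma\in A^2(\Ss'\times_{B'}\Ss')_\QQ$ acts as zero on $H^{2,0}$ of the fibres. Then there is an integer $N$ such that $\Gamma_b^N$ acts as zero on $T(S'_b)$ for \emph{all} $b\in B'(\C)$.
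\end{theorem}

\begin{proof}
(i) Combine proposition \ref{generic} and corollary \ref{vg}.

(ii) The kernel of $\Gamma$ on $H^2(S)$ is a sub-Hodge structure containing $H^{2,0}(S)$, so it contains $H^2_{tr}(S)$. With $\pi$ as in proposition \ref{kmp}, the correspondence $\pi\Gamma\pi$ is therefore homologically trivial. By (i), $(\pi\Gamma\pi)^N=0$ for some $N$. Since $\pi\Gamma\pi$ and $\Gamma$ agree modulo the ideal of degenerate correspondences, $\Gamma^N$ is degenerate.

(iii) Choose a countable field $k'$ over which the family, the map $B'\to B$ and the cycle $\Gamma$ are defined. Let $b_1\in B'(\C)$ be $k'$-generic. Its image in $B$ is $k'$-generic, so by (ii) some power $\Gamma_{b_1}^N$ is degenerate.

The embedding $k'(B')\subset\C$ given by $b_1$ extends to a field isomorphism $\overline{\C(B')}\cong\C$. Hence $\Gamma^N$ is degenerate on the geometric generic fibre. It is then degenerate over a finite extension of $\C(B')$ and, by pushforward, over $\C(B')$ itself. So there are a dense open $U\subset B'$ and a closed subset $\DD\subset\Ss'_U$, with fibres of dimension at most $1$, such that $\Gamma^N$ vanishes on $(\Ss'_U\setminus\DD)\times_U(\Ss'_U\setminus\DD)$.

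Given $b\in B'(\C)$, choose a smooth curve $C'\to B'$ whose image contains $b$ and meets $U$. Let $\Ss^\circ\subset\Ss'_{C'}$ be the complement of the closure of the preimage of $\DD$. As the base is a curve, $\Ss^\circ$ meets every fibre in a dense open subset. On $\Ss^\circ\times_{C'}\Ss^\circ$ the class $\Gamma^N$ is supported on finitely many fibres. The fibres have trivial normal bundle, so this class restricts to zero on each of them. Thus $\Gamma_b^N$ is degenerate, and it acts as zero on $T(S'_b)$.
\end{proof}

\begin{remark}
When $W$ is a point, the fibres are regular and $B'=B$, part (iii) is \cite[Theorem 0.3]{V2}. For K3 surfaces of low degree, Voisin obtained the nilpotence in (ii) on every fibre, assuming that the Kuga--Satake correspondence is algebraic \cite[Corollary 0.9]{V2}.
\end{remark}

\section{Some corollaries}

We first record consequences in which nilpotence no longer appears.

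\begin{corollary}\label{exact}
Let $S$ be as in theorem \ref{main}.

\noindent
(i) Conjecture \ref{conj} holds for every idempotent $\Gamma\in A^2(S\times S)_\QQ$.

\noindent
(ii) Every non-zero direct summand of the rational Chow motive of $S$ has non-zero cohomology.

\noindent
(iii) Let $S'$ be any smooth projective surface, and let $\Gamma\in A^2(S'\times S)_\QQ$. Suppose that $\Gamma^*\colon H^{2,0}(S)\to H^{2,0}(S')$ is injective. Then $\Gamma_*\colon T(S')\to T(S)$ is surjective and $\Gamma^*\colon T(S)\to T(S')$ is injective.
\end{corollary}

\begin{proof}
Parts (i) and (ii) hold because a nilpotent idempotent is zero.

For (iii), put $u:=\Gamma\circ{}^t\Gamma\in\cor(S)$. For $0\neq\omega\in H^{2,0}(S)$ we have
\[ \int_S u_*\omega\wedge\bar\omega=\int_{S'}\Gamma^*\omega\wedge\overline{\Gamma^*\omega}>0\ . \]
So $u$ is bijective on $H^{2,0}(S)$, and hence on $H^2_{tr}(S)$. By Cayley--Hamilton, there is $Q\in\QQ[t]$ with $Q(0)=1$ such that $Q(u)$ acts as zero on $H^{2,0}(S)$. By theorem \ref{main}(ii), a power $Q(u)^N$ acts as zero on $T(S)$. As $Q^N$ has constant term $1$, the map $u_*=\Gamma_*\Gamma^*$ is bijective on $T(S)$.
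\end{proof}

\begin{corollary}\label{camp}
Let $\Lambda$ be one of the two linear systems of notation \ref{not}. Let $V$ be a very general member of $\Lambda$, or of any subsystem of dimension at least $2$ that contains a smooth surface. Then every $\Gamma\in A^2(V\times V)_\QQ$ acting as zero on $H^{2,0}(V)$ acts nilpotently on $T(V)$. In particular, $T(V)^G=0$.
\end{corollary}

\begin{proof}
The first assertion follows from proposition \ref{examples}(i) and theorem \ref{main}. For the second, the idempotent $\Delta_G$ acts as zero on $H^{2,0}(V)$, because $H^{2,0}(V)^G=0$.
\end{proof}

This gives $A^2(V/G)=\ZZ$ for the very general surface in either family. The specialization step of \cite{Lat} (Proposition 1.3 there) then yields \cite[Theorem 4.1]{Lat}.

\begin{corollary}\label{p3}
Let $S=\{F=0\}\subset\PP^3$ be a smooth surface. Assume that two of the coefficients of $F$ are algebraically independent over the subfield of $\C$ generated by the other coefficients. Then $S$ satisfies the conclusions of theorem \ref{main}(i), (ii) and of corollary \ref{exact}.
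\end{corollary}

\begin{proof}
Write $F=F_0+sM_1+tM_2$, where $s,t$ are the two coefficients and $M_1,M_2$ are the corresponding monomials. Let $k$ be the field generated by the coefficients of $F_0$. If $F_0=0$, then $S$ is a plane or a quadric and $\NN(S)=0$. Otherwise $F_0,M_1,M_2$ span a net defined over $k$, and $S$ is a $k$-generic member of it. Proposition \ref{examples}(i) and theorem \ref{main} apply.
\end{proof}

\begin{remark}
The argument does not extend to pencils, because $\Ss\times_B\Ss$ then no longer dominates $W\times W$. A version for pencils would cover \emph{every} smooth surface $x_3^d=F(x_0,x_1,x_2)$, since the pencil $tx_3^d=F$ is isotrivial.
\end{remark}

\section{Higher dimension}

In higher dimension the Lefschetz $(1,1)$ theorem no longer suffices. We describe $\cor(X_\eta)$ directly, in the manner of \cite{V3}.

\begin{theorem}\label{high}
Let $W$ be a smooth projective variety of dimension $n+c$ with finite-dimensional motive, where $n,c\ge1$. Let $\phi\colon W\to\PP^N$ be a finite morphism. Let
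\[ X=\phi^{-1}(H_1\cap\dots\cap H_c)\ , \]
where $(H_1,\dots,H_c)$ is a very general tuple of hypersurfaces of degrees $d_1,\dots,d_c\ge1$. Assume one of the following:

\noindent
(a) $d_c\ge3$;

\noindent
(b) $\phi$ is an embedding and $H_n(X)\to H_n(W)$ is not injective.

\noindent
Then every homologically trivial $\Gamma\in A^n(X\times X)_\QQ$ is nilpotent.
\end{theorem}

\begin{proof}
Let $E:=\bigoplus_i H^0(\PP^N,\OO(d_i))$. Let $B\subset E$ be the open set of those $b$ for which $X_b$ is smooth of dimension $n$. Let $K=\C(B)$, and let $\iota\colon X_\eta\to W_K$ be the inclusion. By corollary \ref{vg}, it suffices to bound the index of nilpotence of an element $\Gamma\in\NN(X_\eta)$.

\smallskip\noindent
\emph{Step 1: generators.} The set $R:=W\times_{\PP^N}W$ has dimension $n+c$. Let $R_1,\dots,R_t$ be its components of that dimension. Consider
\[ J:=\{(b,x,y)\in E\times W\times W\ \vert\ x,y\in X_b\}\ , \]
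whose generic fibre over $E$ is $X_\eta\times_K X_\eta$.

Over $(W\times W)\setminus R$, the set $J$ is a vector bundle of rank $\dim E-2c$. By homotopy invariance and localization, $\Gamma$ therefore agrees outside $R$ with the restriction of some $\delta\in A^n(W\times W)_\QQ$.

Over $R$, the set $J$ is a vector bundle of rank $\dim E-c$. So the part of $X_\eta\times_K X_\eta$ lying over $R$ has dimension $n$. Its components of dimension $n$ are the generic fibres $Z_j$ of the varieties $J\vert_{R_j}$ over $E$. Hence
\begin{equation}\label{gen} \Gamma=\iota^*\delta\iota_*+\sum_j a_jZ_j\ ,\qquad a_j\in\QQ\ . \end{equation}
For general $b$, the cycle $\delta\vert_{X_b\times X_b}+\sum_j a_jZ_{j,b}$ is homologically trivial.

\smallskip\noindent
\emph{Step 2: all $a_j$ vanish.} In case (b), $t=1$ and $Z_1$ is the diagonal. The cycle above acts as multiplication by $a_1$ on the kernel of $H_n(X_b)\to H_n(W)$. So $a_1=0$.

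In case (a), let $\Omega\subset\phi(W)$ be a small ball around a general point $o$. Its preimage is a disjoint union of balls $\Omega_p$, each mapping isomorphically to $\Omega$. Each graph $\Omega_p\times_\Omega\Omega_q$ lies in exactly one $R_j$. Each $R_j$ maps onto $\phi(W)$, so it contains at least one such graph.

On a chart of $\PP^N$, choose affine linear functions $y_1,\dots,y_{n+c}$ which restrict to local coordinates on $\phi(W)$ centred at $o$. As $d_c\ge3$, there is a point $b_0\in E$ whose equations on this chart are
\[ y_{n+2}=\dots=y_{n+c}=0\ ,\qquad y_1^3+y_2^2+\dots+y_{n+1}^2=0\ . \]
These define an $A_2$ singularity at $o$. For general $b$ close to $b_0$, the set $\phi(X_b)\cap\Omega$ contains a Milnor fibre of this singularity. So it contains two vanishing $n$-cycles $\sigma,\tau$ with $\sigma\cdot\tau=\pm1$.

Let $\sigma_p\subset X_b\cap\Omega_p$ and $\tau_q\subset X_b\cap\Omega_q$ be their lifts, and pair our homologically trivial cycle with $\sigma_p\times\tau_q$. The term $\delta$ contributes $0$, because $\sigma_p$ is a boundary in $\Omega_p\subset W$. The cycle $Z_{j,b}$ contributes $\pm1$ if $R_j$ contains $\Omega_p\times_\Omega\Omega_q$, and $0$ otherwise. Letting $(p,q)$ vary, we find that all $a_j$ are zero.

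\smallskip\noindent
\emph{Step 3: the bound.} We conclude as in \cite[Proposition 2.8]{LNP}. Equation (\ref{gen}) now reads $\Gamma=\iota^*\delta\iota_*$. Put $u:=\delta\iota_*\iota^*\in\cor(W_K)$. Then
\[ u^2=\delta\iota_*\Gamma\iota^*\in\NN(W_K)\ ,\qquad \Gamma^{m+1}=\iota^*u^m\delta\iota_*\quad(m\ge0)\ . \]
By theorem \ref{kimura} there is an integer $\nu$, independent of $\Gamma$, with $\NN(W_K)^\nu=0$. It follows that $\Gamma^{2\nu+1}=0$.
\end{proof}

\begin{corollary}\label{ci}
Let $X\subset\PP^N$ be a very general complete intersection of dimension $n$. Then every homologically trivial $\Gamma\in A^n(X\times X)_\QQ$ is nilpotent.
\end{corollary}

\begin{proof}
If $X$ is a finite set, a linear space or a quadric, then $\NN(X)=0$. Otherwise the primitive cohomology of $X$ is non-zero, and theorem \ref{high}(b) applies with $W=\PP^N$.
\end{proof}

\end{document}
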